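\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definitionintro}[theoremintro]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Explicit generic bounds for tight closure]{Explicit and optimal generic bounds for Frobenius closure and tight closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit generic degree bounds for tight closure and Frobenius closure in standard-graded algebras of any dimension $d+1$, provided that the number of ideal generators is large in terms of $d$ alone. To obtain them we prove the Fr\"oberg conjecture for $n\ge n_0(d)$ forms of any constant degree, and for a corresponding range of mixed degrees. The bound for Frobenius closure is optimal and needs no normality. The bound for tight closure extends to local rings, where it is optimal as well. In small characteristic we lower the tight closure bound of Brenner and Fischbacher-Weitz. For $d+2$ forms of constant degree in characteristic two we find its best possible value.
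\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a standard-graded algebra of dimension $d+1\ge2$ over an algebraically closed field $k$ of characteristic $p>0$. Let $I=(f_1,\ldots,f_n)$, $n\ge d+1$, be generated by general forms of positive degrees $a_1,\ldots,a_n$. From which degree on does the tight closure of $I$ contain every form?

We first fix the terminology. The letter $q$ denotes a power of $p$, and $I^{[q]}=(f_1^q,\ldots,f_n^q)$. An element $h$ lies in the \emph{Frobenius closure} $I^F$ if $h^q\in I^{[q]}$ for some $q$. It lies in the \emph{tight closure} $I^*$ if $ch^q\in I^{[q]}$ for all large $q$ and some fixed $c$ outside the minimal primes \cite{HH}. As in \cite{BF}, a statement holds \emph{generically} if it holds on a non-empty open subset of $\prod_iR_{a_i}$, and \emph{countably generically} if it holds on a countable intersection of such subsets. It holds \emph{in the generic point} if it holds for the forms $G_i=\sum_\nu W_{i\nu}y_{i\nu}$ in $k(W)\otimes_kR$, where the $W_{i\nu}$ are indeterminates and the $y_{i\nu}$ span $R_{a_i}$.

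Put $P=k[x_0,\ldots,x_d]$. Let $m_0$ be the least integer such that $P_{m_0}\subseteq(g_1,\ldots,g_n)$ for some forms $g_i\in P_{a_i}$. Brenner and Fischbacher-Weitz \cite[Theorem 3.4]{BF} proved that $R_{m_0+d}\subseteq I^*$ in the generic point and countably generically. They also proved, for generic $I$, that $R_{m_0+d+1}\subseteq I^F$ if $R$ is normal, and that $R_{m_0+d+1+a(R)}\subseteq I$ if $R$ is Cohen-Macaulay.

These bounds are explicit only where $m_0$ is known. The Fr\"oberg conjecture \cite{Fr} predicts that the Hilbert series of $P/(g_1,\ldots,g_n)$, for generic $g_i$, is the series $\prod_i(1-z^{a_i})/(1-z)^{d+1}$ cut off before its first non-positive coefficient. It is known for $d\le2$ \cite{Fr,An}, for $n\le d+1$, and for $n=d+2$ in characteristic zero \cite{St}. We determine $m_0$ in every dimension when there are many generators. Write $N_d(t)=\dim_kP_t$, so that $N_d(t)=\binom{t+d}{d}$ for $t\ge0$ and $N_d(t)=0$ for $t<0$.

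\begin{definitionintro}\label{def}
Put $\lambda_0=1$ and
\[\lambda_d=\max\{(2d+2)^{1/d}\lambda_{d-1},\ 12d(d+1)\}\quad\text{for }d\ge1.\]
For a degree type $(a_1,\ldots,a_n)$ let
\[m=\min\Big\{t\ge0:\ \sum_{i=1}^nN_d(t-a_i)\ge N_d(t)\Big\}.\]
The type is \emph{admissible} if $N_d(m)\ge\lambda_d^d\,N_d(m-a_i)$ for all $i$ with $a_i<m$.
\end{definitionintro}

Every type in which the smallest degree occurs at least
\[n_0(d)=\lceil(d+1)\lambda_d^d\rceil=\exp\big(O(d\log^2(d+1))\big)\]
times is admissible (Lemma \ref{admissible}). This threshold does not depend on the degrees.

\begin{theoremintro}\label{main}
Let $(a_1,\ldots,a_n)$ be admissible. Then $m_0=m$, and the following statements hold for every standard-graded $k$-algebra $R$ of dimension $d+1$.
\begin{enumerate}
\item[(a)] We have $R_{m+d}\subseteq I^*$ in the generic point and countably generically. No bound below $m+\lceil d/2\rceil$ holds for all $R$.
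\item[(b)] We have $R_{m+d+1}\subseteq I^F$ generically. No smaller bound holds for all $R$.
\item[(c)] If $R$ is generated in degrees $\le r$ as a module over a graded Noether normalization $P\subseteq R$, then $R_{m+r}\subseteq I$ generically.
\item[(d)] Let $(A,\mathfrak n)$ be a Noetherian local ring of characteristic $p$ with residue field $k$. Let $J$ be an ideal of positive height and analytic spread $d+1$. If the elements $f_i\in J^{a_i}$ have countably generic classes in $J^{a_i}/\mathfrak nJ^{a_i}$, then the integral closure of $J^{m+d}$ lies in $(f_1,\ldots,f_n)^*$. No smaller exponent works for all $A$ and $J$.
\end{enumerate}
\end{theoremintro}

With $m_0$ in place of $m$, the four inclusions and the optimality in (b) and (d) hold for \emph{every} degree type. So the normality and Cohen-Macaulay hypotheses of \cite{BF} can be dropped; for a Cohen-Macaulay ring one has $r=d+1+a(R)$. The main work lies in the equality $m_0=m$, which comes from the following result.

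\begin{theoremintro}\label{froeberg}
Let $k$ be any infinite field, and let $g_i\in P_{a_i}$ be generic.
\begin{enumerate}
\item[(a)] If $N_d(t)\ge\lambda_d^d\,N_d(t-a_i)$ for all $i$ with $a_i<t$, then
\[\dim_k\big(P/(g_1,\ldots,g_n)\big)_t=\max\Big\{0,\ N_d(t)-\sum_iN_d(t-a_i)\Big\}.\]
\item[(b)] The Fr\"oberg conjecture holds for every admissible degree type. In particular it holds for $n\ge n_0(d)$ forms of degree $a$, for every $a$.
\end{enumerate}
\end{theoremintro}

For forms of constant degree $a$, the conjecture was proved in degree $a+1$ by Hochster and Laksov \cite{HL}. Boij, Dannetun and Lundqvist \cite{BDL} proved it in degree $a+2$ for $a>2$, and in all degrees below $2a$ when $d$ is large in terms of $a$. Criteria for other degrees are due to Aubry \cite{Au}, Migliore and Mir\'o-Roig \cite{MM} and Nenashev \cite{Ne}, and to Blomenhofer and Casarotti \cite{BC} for mixed degrees. Fr\"oberg, Ottaviani and Shapiro \cite{FOS} showed over $\mathbb C$ that $\ell^d$ general forms of degree $(\ell-1)b$ generate all forms of degree $\ell b$. We know of no pair $d\ge3$, $n\ge d+3$ for which the conjecture had been proved for all $a$.

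The proof of Theorem \ref{froeberg} has four steps.
\begin{enumerate}
\item[1.] We pass to a statement about matrices of forms with prescribed zero entries. Their rank is bounded below by the value of a flow from the source summands to the target summands (Proposition \ref{matrix}).
\item[2.] We cut every summand into slices according to the power of $x_d$. We then distribute the flow so that consecutive source slices go to target slices at least two apart (Lemma \ref{distribute}).
\item[3.] The flow may be assumed to be supported on a forest. This allows us to choose compatible convex weights on the slices.
\item[4.] The weights degenerate the matrix to one in a variable fewer, with independent entries, and we conclude by induction.
\end{enumerate}
Slicing along a hyperplane is the idea of the Horace method \cite{Hi}. The distribution in Step 2 is a discrete variant of Knothe's monotone rearrangement \cite{Kn}. Convex weights are used in a similar way for resultant matrices \cite{CE}.

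Our third result concerns the summand $d$ in the bound $m_0+d$. It requires no admissibility.

\begin{theoremintro}\label{small}
Let $n\ge d+2$, and let $R$ be a standard-graded $k$-algebra of dimension $d+1$. If
\[pt\ge(p-1)(a_1+\cdots+a_{d+1})+a_{d+2},\]
then $R_t\subseteq I^*$ in the generic point and countably generically. For $p=2$ the resulting bound is optimal for $d+2$ forms of constant degree, and for any number $n\ge d+2$ of linear forms.
\end{theoremintro}

For linear forms this replaces $m_0+d=d+1$ by $d+1-\lfloor d/p\rfloor$. For $p=2$ and $d+2$ forms of degree $a$ it gives $\lceil(d+2)a/2\rceil$, which is $\lfloor d/2\rfloor$ below the bound of \cite[Corollary 4.6]{BF}. The latter improvement fails in large characteristic (Example \ref{lines}). Remark \ref{open} lists what remains open.

\section{Distributing a flow over slices}

In this section $d\ge1$, and we write $N=N_d$ and $N'=N_{d-1}$. For $s,\sigma\ge0$ we have
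\begin{gather}
N(s)-N(s-1)=N'(s)=\frac d{s+d}N(s),\qquad N(s-1)=\frac sdN'(s),\label{id1}\\
\frac{N(\sigma)}{N(s)}=\prod_{i=1}^d\frac{\sigma+i}{s+i}.\label{id2}
\end{gather}
In particular $N(s)\le(d+1)N(s-1)$ for $s\ge1$. The first lemma puts summands of different degrees on a common grid.

\begin{lemma}\label{grid}
Let $0\le c\le b$. There are a non-decreasing surjection $\phi:\{0,\ldots,b\}\to\{0,\ldots,c\}$ and numbers $\mu_0,\ldots,\mu_b$ such that
\[\sum_{\phi(j)=s}\mu_j=\frac{N'(s)}{N(c)}\qquad\text{and}\qquad\frac12\,\frac{N'(j)}{N(b)}\le\mu_j\le(d+1)\frac{N'(j)}{N(b)}.\]
\end{lemma}

\begin{proof}
Put $\xi_j=N(j)/N(b)$ and $\delta_j=\xi_j-\xi_{j-1}=N'(j)/N(b)$. The intervals
\[J_s=\Big(\frac{N(s-1)}{N(c)},\ \frac{N(s)}{N(c)}\Big],\qquad0\le s\le c,\]
partition $(0,1]$. Define $\phi$ by $\xi_j\in J_{\phi(j)}$.

To see that $\phi$ is surjective, fix $s$ and take the largest $j\le b$ with $\xi_j\le N(s)/N(c)$. Then $j\ge s$. If $j=b$, then $s=c$ and $\xi_j\in J_s$. Otherwise
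\[\xi_j=\xi_{j+1}\frac{j+1}{j+1+d}>\frac{N(s)}{N(c)}\cdot\frac s{s+d}=\frac{N(s-1)}{N(c)},\]
so again $\xi_j\in J_s$. Being a non-decreasing surjection, $\phi$ satisfies $\phi(j)\le j$.

Let $\phi^{-1}(s)=\{j_1,\ldots,j_2\}$ and $T=\delta_{j_1}+\cdots+\delta_{j_2}$. Since $j_1\ge s$,
\[\delta_{j_1}=\xi_{j_1}\frac d{j_1+d}\le\frac{N(s)}{N(c)}\cdot\frac d{s+d}=|J_s|.\]
Hence $T\le\delta_{j_1}+|J_s|\le2|J_s|$. If $j_2=b$, then $|J_s|\le T$. If $j_2<b$, then $\delta_{j_2+1}\le d\,\delta_{j_2}$, and so $|J_s|\le T+\delta_{j_2+1}\le(d+1)T$. The numbers $\mu_j=\delta_j|J_s|/T$, for $\phi(j)=s$, therefore have the required properties.
\end{proof}

\begin{lemma}\label{distribute}
Let $t\ge0$, and let $U$ be a finite set. For $u\in U$ let $b_u\ge0$ be an integer and let $0<\pi_u\le N(b_u)$. Suppose that $\sum_u\pi_u\le N(t)$, and that $N(t)\ge\lambda_d^dN(b_u)$ whenever $b_u\ge1$. Then there are numbers $\pi_u(s,\sigma)\ge0$, for $0\le s\le b_u$ and $0\le\sigma\le t$, with the following properties.
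\begin{enumerate}
\item[(a)] $\sum_\sigma\pi_u(s,\sigma)=\pi_uN'(s)/N(b_u)$ and $\sum_{u,s}\pi_u(s,\sigma)\le N'(\sigma)$.
\item[(b)] If $\pi_u(s,\sigma)>0$ and $\pi_u(s+1,\sigma')>0$, then $\sigma'\ge\sigma+2$.
\item[(c)] If $\pi_u(s,\sigma)>0$ and $s\ge1$, then $N'(\sigma)\ge\lambda_{d-1}^{d-1}N'(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After adding elements with $b_u=0$, we may assume that $\sum_u\pi_u=N(t)$. Let $b=\max_ub_u$. If $b=0$, take $\pi_u(0,\sigma)=\pi_uN'(\sigma)/N(t)$.

Suppose that $b\ge1$, and put $\rho=N(t)/N(b)\ge\lambda_d^d$. Every $\pi_u$ is at most $N(t)/3$. So there is a partition $U=U_1\sqcup U_2$ with $\sum_{u\in U_i}\pi_u\ge N(t)/3$ for $i=1,2$. Let $\phi_u$ and $\mu_{u,j}$ be given by Lemma \ref{grid} for $c=b_u$.

Cut $[0,N(t)]$ into consecutive blocks
\[B_{0,1},\ B_{0,2},\ B_{1,1},\ B_{1,2},\ \ldots,\ B_{b,1},\ B_{b,2},\]
where $B_{j,i}$ consists of one interval $X_{u,j}$ of length $\pi_u\mu_{u,j}$ for each $u\in U_i$. The lengths add up to $N(t)$. The estimates of Lemma \ref{grid} give
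\begin{equation}\label{blocks}
|B_{j,i}|\ge\frac\rho6N'(j),\qquad B_{j,i}\subseteq\Big[\frac\rho2N(j-1),\ (d+1)\rho N(j)\Big].
\end{equation}
Let $\Sigma_\sigma$ be the open interval from $N(\sigma-1)$ to $N(\sigma)$, which has length $N'(\sigma)$. Define
\[\pi_u(s,\sigma)=\sum_{\phi_u(j)=s}|X_{u,j}\cap\Sigma_\sigma|.\]
Then (a) holds.

We claim that $N'(\sigma)\le\rho N'(j)/12$ whenever $\Sigma_\sigma$ meets $B_{j,i}$. Suppose not. By \eqref{id1} and \eqref{blocks},
\[\frac\sigma dN'(\sigma)=N(\sigma-1)<(d+1)\rho N(j)=(d+1)\rho\,\frac{j+d}dN'(j).\]
Thus $\sigma<12(d+1)(j+d)\le12d(d+1)(j+1)$, and so $\sigma+1\le\lambda_d(j+1)$. The product formula \eqref{id2} for $N'$ now gives $N'(\sigma)/N'(j)\le\lambda_d^{d-1}\le\rho/12$, a contradiction.

So every $\Sigma_\sigma$ meeting a block is at most half as long as that block. Hence each block contains some $\Sigma_\tau$ entirely. For $j<j'$ a whole block lies between $X_{u,j}$ and $X_{u,j'}$, namely $B_{j,2}$ if $u\in U_1$ and $B_{j',1}$ if $u\in U_2$. This proves (b).

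In the situation of (c), the interval $\Sigma_\sigma$ meets a block $B_{j,i}$ with $j\ge\phi_u(j)=s$. By \eqref{blocks},
\[N(\sigma)\ge\frac\rho2N(s-1)\ge\frac\rho{2d+2}N(s)\ge\lambda_{d-1}^dN(s).\]
In particular $\sigma\ge s$, so the factors in \eqref{id2} are non-increasing in $i$. The product of the first $d-1$ of them is $N'(\sigma)/N'(s)$, and it is therefore at least $\lambda_{d-1}^{d-1}$.
\end{proof}

\section{Degeneration argument}

In this section and the next, $k$ is any infinite field.

\begin{proposition}\label{matrix}
Let $d\ge0$. Let $(b_u)_{u\in U}$ and $(t_v)_{v\in V}$ be finite families of non-negative integers, and let $\pi_{uv}\ge0$ be real numbers satisfying the following conditions.
\begin{enumerate}
\item[(i)] $\sum_v\pi_{uv}\le N_d(b_u)$ and $\sum_u\pi_{uv}\le N_d(t_v)$.
\item[(ii)] If $\pi_{uv}>0$, then $t_v\ge b_u$. If in addition $b_u\ge1$, then $N_d(t_v)\ge\lambda_d^dN_d(b_u)$.
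\end{enumerate}
Then there are forms $g_{uv}\in P_{t_v-b_u}$, with $g_{uv}=0$ whenever $\pi_{uv}=0$, such that the $k$-linear map
\[\bigoplus_uP_{b_u}\longrightarrow\bigoplus_vP_{t_v},\qquad(w_u)_u\longmapsto\Big(\sum_ug_{uv}w_u\Big)_v\]
has rank at least $\sum_{u,v}\pi_{uv}$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the bipartite graph on $U\sqcup V$ whose edges are the pairs with $\pi_{uv}>0$. We use induction on $d$.

For $d=0$ all summands are one-dimensional. By (i), every vertex cover of $\Gamma$ has at least $\sum\pi_{uv}$ elements. By K\"onig's theorem, $\Gamma$ has a matching with at least that many edges. Take $g_{uv}=x_0^{t_v-b_u}$ on this matching and $g_{uv}=0$ elsewhere. From now on let $d\ge1$.

\emph{Reduction to a forest.} If $\Gamma$ contains a cycle, add and subtract the same amount alternately along it until one of its weights becomes zero. This preserves all row and column sums and creates no new edge. So we may assume that $\Gamma$ is a forest.

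\emph{Slicing.} Put $P'=k[x_0,\ldots,x_{d-1}]$ and decompose
\begin{equation}\label{slices}
P_{b_u}=\bigoplus_{s=0}^{b_u}x_d^{b_u-s}P'_s,\qquad P_{t_v}=\bigoplus_{\sigma=0}^{t_v}x_d^{t_v-\sigma}P'_\sigma.
\end{equation}
For each $v$, apply Lemma \ref{distribute} to $t_v$ and the positive numbers among the $\pi_{uv}$. Call the resulting numbers $\pi_{uv}(s,\sigma)$, and put $\pi_{uv}(s,\sigma)=0$ if $\pi_{uv}=0$.

For an edge $(u,v)$ let $h(s)=h_{uv}(s)$ be the largest $\sigma$ with $\pi_{uv}(s,\sigma)>0$. It exists by part (a) of the lemma. By part (b), $h(s+1)\ge h(s)+2$, and $\pi_{uv}(s,\sigma)>0$ implies
\begin{equation}\label{gap}
\begin{aligned}
\sigma+j&\le h(s+j)&&\text{for }0\le j\le b_u-s,\\
\sigma-j&\ge h(s-j)+1&&\text{for }1\le j\le s.
\end{aligned}
\end{equation}
In particular $\sigma\ge s$ and $t_v-\sigma\ge b_u-s$.

Regard the pairs $(u,s)$ as sources of degree $s$ and the pairs $(v,\sigma)$ as targets of degree $\sigma$. By parts (a) and (c) of the lemma, the numbers $\pi_{uv}(s,\sigma)$ satisfy (i) and (ii) for $d-1$. Their sum is $\sum\pi_{uv}$. By induction there are forms $g'_{uv}(s,\sigma)\in P'_{\sigma-s}$, vanishing whenever $\pi_{uv}(s,\sigma)=0$, which define a map
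\[\Phi':\bigoplus_{u,s}P'_s\longrightarrow\bigoplus_{v,\sigma}P'_\sigma\]
of rank at least $\sum\pi_{uv}$. Using \eqref{slices}, we view $\Phi'$ as a map $\bigoplus_uP_{b_u}\to\bigoplus_vP_{t_v}$.

\emph{Weights.} We choose strictly increasing sequences of rational numbers $\zeta_u(0),\ldots,\zeta_u(b_u-1)$ and $\eta_v(0),\ldots,\eta_v(t_v-1)$ such that
\begin{equation}\label{interlace}
\eta_v(h_{uv}(s))<\zeta_u(s)<\eta_v(h_{uv}(s)+1)
\end{equation}
for every edge $(u,v)$ and all $0\le s<b_u$. Note that $h_{uv}$ is strictly increasing and that $h_{uv}(s)+1\le t_v-1$ for $s<b_u$. So for a single edge either of the two sequences can be chosen once the other is given. Since $\Gamma$ is a forest, we can make all choices by moving outwards from one vertex in each component. After scaling, all these numbers are integers. Put
\[\varphi_u(s)=\sum_{j<s}\zeta_u(j),\qquad\psi_v(\sigma)=\sum_{j<\sigma}\eta_v(j).\]

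\emph{Degeneration.} For $\varepsilon\in k^\times$ define
\[g_{uv}=\sum_{\pi_{uv}(s,\sigma)>0}\varepsilon^{\psi_v(\sigma)-\varphi_u(s)}\,x_d^{(t_v-\sigma)-(b_u-s)}\,g'_{uv}(s,\sigma)\ \in P_{t_v-b_u},\]
and let $\Phi_\varepsilon$ be the corresponding map. Let $D_\varepsilon$ multiply the source slice $(u,s)$ by $\varepsilon^{\varphi_u(s)}$. Let $E_\varepsilon$ multiply the target slice $(v,\sigma)$ by $\varepsilon^{-\psi_v(\sigma)}$.

The term of $g_{uv}$ indexed by $(s,\sigma)$ maps the slice $(u,s')$ to the slice $(v,\sigma+s'-s)$. In $E_\varepsilon\Phi_\varepsilon D_\varepsilon$ this contribution carries the factor $\varepsilon^e$, where
\[e=\big(\varphi_u(s')-\varphi_u(s)\big)-\big(\psi_v(\sigma+s'-s)-\psi_v(\sigma)\big).\]
For $s'=s$ we have $e=0$. Otherwise
\[e=\begin{cases}
\sum_{j=0}^{s'-s-1}\big(\zeta_u(s+j)-\eta_v(\sigma+j)\big)&\text{if }s'>s,\\[3pt]
\sum_{j=1}^{s-s'}\big(\eta_v(\sigma-j)-\zeta_u(s-j)\big)&\text{if }s'<s,
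\end{cases}\]
and every summand is positive by \eqref{gap} and \eqref{interlace}. Thus $E_\varepsilon\Phi_\varepsilon D_\varepsilon$ is a polynomial in $\varepsilon$ with constant term $\Phi'$. For all but finitely many $\varepsilon$, the rank of $\Phi_\varepsilon$ is therefore at least that of $\Phi'$.
\end{proof}

\section{The Fr\"oberg conjecture for many generators}

\begin{lemma}\label{admissible}
If the smallest degree $a$ of a degree type occurs at least $(d+1)\lambda_d^d$ times, then the type is admissible.
\end{lemma}

\begin{proof}
We may assume that $m>a$. By the minimality of $m$,
\[N_d(m)\ge N_d(m-1)>(d+1)\lambda_d^dN_d(m-1-a)\ge\lambda_d^dN_d(m-a).\]
Moreover $N_d(m-a)\ge N_d(m-a_i)$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{froeberg}]
(a) Let $U=\{i:a_i\le t\}$, which we may assume to be non-empty. Put $b_i=t-a_i$ and $S=\sum_{i\in U}N_d(b_i)$. Apply Proposition \ref{matrix} with a single target of degree $t$ and with
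\[\pi_i=\min\{1,N_d(t)/S\}\cdot N_d(b_i).\]
It gives forms $g_i$ for which $\bigoplus_iP_{t-a_i}\to P_t$ has rank $\min\{S,N_d(t)\}$. This is the largest possible rank, so it is attained on an open set.

(b) By \eqref{id2}, the ratio $N_d(t)/N_d(t-a_i)$ is non-increasing for $t\ge a_i$. So (a) applies to every $t\le m$. The generic Hilbert function is therefore $N_d(t)-\sum_iN_d(t-a_i)>0$ for $t<m$, and it is zero from $m$ on. In particular $m_0=m$.

Since $N_d(2a_i)\le2^dN_d(a_i)$ and $\lambda_d>2$, admissibility forces $m<2a_i$ for all $i$. Hence, for $t\le m$, the coefficient of $z^t$ in $\prod_i(1-z^{a_i})/(1-z)^{d+1}$ is $N_d(t)-\sum_iN_d(t-a_i)$. So the Hilbert series is the predicted one. The last assertion follows from Lemma \ref{admissible}.
\end{proof}

\section{From the polynomial ring to graded and local rings}

From here on $k$ is again algebraically closed of characteristic $p$. As in \cite{BF}, we specialize the generators into a Noether normalization and use semicontinuity. In place of cohomology we use a pigeonhole argument like the one in the tight closure proof of the Brian\c con-Skoda theorem \cite{HH}. This is why no hypothesis on $R$ is needed. The degree type is arbitrary in this section.

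\begin{lemma}\label{powers}
Suppose that $R$ is generated in degrees $\le r$ over a graded Noether normalization $P$. For each $q$ there is a non-empty open subset $Z_q\subseteq\prod_iR_{a_i}$ on which
\[R_t\subseteq I^{[q]}\qquad\text{for all }t\ge q(m_0+d)-d+r.\]
The same inclusion holds in the generic point.
\end{lemma}

\begin{proof}
Choose $g_i\in P_{a_i}$ with $P_{m_0}\subseteq(g_1,\ldots,g_n)$. A monomial $x^\alpha$ of degree at least $q(m_0+d)-d$ satisfies
\[\sum_j\lfloor\alpha_j/q\rfloor\ge\frac{|\alpha|-(d+1)(q-1)}q>m_0-1.\]
So it is divisible by the $q$-th power of a monomial of degree $m_0$, and it lies in $(g_1^q,\ldots,g_n^q)$.

Let $t=q(m_0+d)-d+r$. Since $R_t=\sum_{j\le r}P_{t-j}R_j$, the map $\bigoplus_iR_{t-qa_i}\to R_t$ given by the $f_i^q$ is surjective for $f_i=g_i$. A maximal minor of this map is thus a non-zero polynomial in the coefficients of the $f_i$. Let $Z_q$ be its non-vanishing locus. The inclusion in higher degrees follows because $R$ is standard-graded.
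\end{proof}

\begin{proposition}\label{transfer}
For every degree type, the inclusions in parts (a)--(d) of Theorem \ref{main} hold with $m_0$ in place of $m$.
\end{proposition}

\begin{proof}
(a) Choose a form $c$ of degree at least $r$ outside the minimal primes of $R$. For $h\in R_{m_0+d}$, Lemma \ref{powers} gives $ch^q\in I^{[q]}$ for all $q$, both on $\bigcap_qZ_q$ and in the generic point.

(b) Fix $q\ge r$. On $Z_q$ we have $h^q\in I^{[q]}$ for all $h\in R_{m_0+d+1}$.

(c) This is the case $q=1$ of Lemma \ref{powers}.

(d) Apply Lemma \ref{powers} to $\bigoplus_tJ^t/\mathfrak nJ^t$, which is a standard-graded $k$-algebra of dimension $d+1$. If the classes of the $f_i$ lie in $\bigcap_qZ_q$, then Nakayama's lemma gives
\[J^{q(m_0+d)+r}\subseteq(f_1^q,\ldots,f_n^q)\qquad\text{for all }q.\]
Let $h$ be integral over $J^{m_0+d}$. An equation of integral dependence gives an $l$ with $J^lh^q\subseteq J^{q(m_0+d)}$ for all $q$. As $J$ has positive height, there is an element $c\in J^{l+r}$ outside the minimal primes. Then $ch^q\in(f_1^q,\ldots,f_n^q)$ for all $q$.
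\end{proof}

Together with Theorem \ref{froeberg}, this proves Theorem \ref{main} except for the lower bounds. These are established in Section \ref{examples}.

\section{A smaller bound in small characteristic}

Hochster, Jeffries, KC and Singh \cite[Theorem 3.1]{HJKS} proved that
\[(f_1\cdots f_{d+1})^{p-1}f_{d+2}\in(f_1^p,\ldots,f_{d+2}^p)\]
in every regular ring of dimension $d+1$ and characteristic $p$. The next lemma is a tight closure version, and its proof uses the same duality. We then exploit the $p$-independence of generic coefficients. This device comes from the anisotropy proofs of Lefschetz theorems \cite{PP,AKOPP}.

\begin{lemma}\label{monomial}
Let $K$ be a field with $[K:K^p]<\infty$. Let $T=K[\theta_1,\ldots,\theta_{d+1},g]$, $d\ge0$, be a graded domain generated by forms of positive degree, and suppose that the $\theta_i$ are a system of parameters. Put $\Theta=\theta_1\cdots\theta_{d+1}$. Then there is a non-zero $c\in T$ such that
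\[c\,(\Theta^{p-1}g)^q\in(\theta_1,\ldots,\theta_{d+1},g)^{[pq]}\qquad\text{for all }q.\]
\end{lemma}

\begin{proof}
The ring $T$ is finite over its subring $T^p$. So there are $T^p$-linearly independent elements $e_j\in T$ and a non-zero $c\in T^p$ with $cT\subseteq\bigoplus_jT^pe_j$.

Put $\mathfrak a=(\theta_1,\ldots,\theta_{d+1})$, and let $w\in\mathfrak a^{[pq]}:g^{pq}$, say $wg^{pq}=\sum_i\theta_i^{pq}v_i$. Write $cw=\sum_jw_j^pe_j$ and $cv_i=\sum_jv_{ij}^pe_j$. Comparing the coefficients of $e_j$ and taking $p$-th roots gives $w_jg^q=\sum_i\theta_i^qv_{ij}\in\mathfrak a^{[q]}$. Therefore
\[cw\,(\Theta^{p-1}g)^q=\sum_je_jw_j^{p-1}(w_jg^q)\,\Theta^{(p-1)q}\in\mathfrak a^{[q]}\Theta^{(p-1)q}\subseteq\mathfrak a^{[pq]}.\]
So $c(\Theta^{p-1}g)^q$ lies in $\mathfrak a^{[pq]}:(\mathfrak a^{[pq]}:g^{pq})$. Since $T$ is a hypersurface ring, $T/\mathfrak a^{[pq]}$ is Artinian and Gorenstein. The double colon is therefore $\mathfrak a^{[pq]}+(g^{pq})$.
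\end{proof}

\begin{proof}[Proof of the inclusion in Theorem \ref{small}]
Put
\[D=(p-1)(a_1+\cdots+a_{d+1})+a_{d+2}.\]
Membership in the tight closure can be tested modulo the minimal primes \cite{HH}, and $D$ does not increase when $d$ is lowered. So we may assume that $R$ is a domain, now allowing $d\ge0$.

Let $K=k(W)$ and $I=(G_1,\ldots,G_n)\subseteq K\otimes R$. The generic forms $G_1,\ldots,G_{d+1}$ are a system of parameters. Apply Lemma \ref{monomial} to $T=K[G_1,\ldots,G_{d+2}]$. For $H=(G_1\cdots G_{d+1})^{p-1}G_{d+2}$ it gives a non-zero $c$ with $cH^q\in I^{[pq]}$ for all $q$. After clearing denominators we may write
\[c=\sum_\alpha c_\alpha W^\alpha,\qquad H=\sum_\beta z_\beta W^\beta\qquad\text{with }c_\alpha,z_\beta\in R.\]
All entries of the exponents $\beta$ are at most $p-1$. The multinomial coefficients in a $(p-1)$-st power are non-zero modulo $p$, and $R$ is standard-graded. Hence the $z_\beta$ span $R_D$.

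Let $q$ be larger than all entries of the exponents $\alpha$. In
\[cH^q=\sum_{\alpha,\beta}c_\alpha z_\beta^q\,W^{\alpha+q\beta}\]
the monomials $W^{\alpha+q\beta}$ are distinct, and all their exponents are less than $pq$. So they are part of a basis of $K$ over $L=k(W_{i\nu}^{pq})$. The generators $G_i^{pq}$ of $I^{[pq]}$ lie in $L\otimes R$. Comparing coefficients in this basis gives $c_\alpha z_\beta^q\in I^{[pq]}$ for all $\alpha$ and $\beta$.

Fix $\alpha$ with $c_\alpha\ne0$. If $h\in R_t$ and $pt\ge D$, then $h^p$ lies in the ideal generated by the $z_\beta$. Hence $c_\alpha h^{pq}\in I^{[pq]}$ for all large $q$, which proves the inclusion in the generic point.

For each such $q$, and for $h$ in a basis of $R_t$, this relation involves finitely many denominators from $k[W]$. So it specializes to all points of a non-empty open set. As $c_\alpha$ is a fixed non-zero element of $R$, the inclusion holds countably generically.
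\end{proof}

\section{Optimality and asymptotic behavior}\label{examples}

The first two examples apply to every degree type.

\begin{example}[Frobenius closure]
Let $R$ be the quotient of $k[y_1,\ldots,y_L]$ by all squarefree monomials of degree $d+2$. It has dimension $d+1$. Like every Stanley-Reisner ring it is $F$-split, so $I^F=I$.

Let $\mathfrak b$ be generated by the squarefree monomials of degree $d+1$. As a module, $\mathfrak b$ is a direct sum of $\binom L{d+1}$ polynomial rings in $d+1$ variables, each shifted by $d+1$. By the definition of $m_0$, each summand contributes to $(\mathfrak b/I\mathfrak b)_{m_0+d}$, for every choice of the $f_i$. In each fixed degree, $R/\mathfrak b$ has dimension $O(L^d)$. For $t=m_0+d$ we get
\[\dim(R/I)_t\ge\dim(\mathfrak b/I\mathfrak b)_t-\sum_i\dim(R/\mathfrak b)_{t-a_i}\ge\binom L{d+1}-O(L^d).\]
This is positive for large $L$. So the bound $m_0+d+1$ for Frobenius closure is optimal.
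\end{example}

\begin{example}[Local rings]
Let $A$ be the localization of $P$ at $(x_0,\ldots,x_d)$, and let $J=(x_0^M,\ldots,x_d^M)$ with $M\ge d+1$. Any classes in $J^{a_i}/\mathfrak nJ^{a_i}$ are represented by forms $f_i=g_i(x_0^M,\ldots,x_d^M)$ with $g_i\in P_{a_i}$. Since $P$ is free over $k[x_0^M,\ldots,x_d^M]$, the ring $P/(f_1,\ldots,f_n)$ is non-zero in degree
\[M(m_0-1)+(d+1)(M-1)\ge M(m_0+d-1).\]
The integral closure of $J^{m_0+d-1}$ is $\mathfrak n^{M(m_0+d-1)}$, and every ideal of $A$ is tightly closed. So the exponent $m_0+d$ is optimal.
\end{example}

\begin{example}[Tight closure]
Put $e=\lceil d/2\rceil$. Let $R$ be the tensor product of $e$ copies of the $M$-th Veronese ring of a polynomial ring in two variables, with one more variable adjoined if $d$ is even. It is a direct summand of a polynomial ring, so it is Cohen-Macaulay and $I^*=I$. Its Hilbert series is
\[\frac{(1+(M-1)z)^e}{(1-z)^{d+1}}.\]
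Thus $M^{-e}\dim R_t$ tends to $N_d(t-e)$ as $M\to\infty$. For $t=m+e-1$ and large $M$, the minimality of $m$ gives $\dim R_t>\sum_i\dim R_{t-a_i}$, and so $R_t\not\subseteq I^*$. This completes the proof of Theorem \ref{main}.

For linear forms we have $m=1$, and $1+e=\lceil(d+2)/2\rceil$ is the bound of Theorem \ref{small} for $p=2$.

Now take $d+2$ forms of degree $a$, the first $d+1$ of which are parameters. Then $\dim(R/I)_t$ is at least the coefficient of $z^t$ in the Hilbert series of $R$ multiplied by $(1-z^a)^{d+2}$. After division by $M^e$, this product tends coefficientwise to
\[z^e(1-z)(1+z+\cdots+z^{a-1})^{d+2}.\]
The coefficients of $(1+z+\cdots+z^{a-1})^{d+2}$ increase strictly up to degree $\lfloor(d+2)(a-1)/2\rfloor$; see \cite{RRR}. So for large $M$ we have $R_t\not\subseteq I^*$ in degree
\[t=e+\lfloor(d+2)(a-1)/2\rfloor=\lceil(d+2)a/2\rceil-1.\]
This completes the proof of Theorem \ref{small}.
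\end{example}

\begin{example}[Dependence on the characteristic]\label{lines}
Consider four linear forms in a ring of dimension three. For $p=2$ the optimal tight closure bound is $2$, by Theorem \ref{small}. We show that it is $m_0+d=3$ for all large $p$.

In $S=k[x,y,z]$ let $\ell_i=x+iy+i^2z$ for $i=1,\ldots,5$, and put $\Delta=\ell_1\cdots\ell_5$. For large $p$ these lines meet in ten distinct points. Let $R$ be generated by the five quartics $\Delta/\ell_i$, placed in degree one. It has dimension three.

Restricting to the five lines shows that $R_1$ is the space of all quartics through the ten points. The fifteen functions $1/(\ell_i\ell_j)$, $i\le j$, are linearly independent: look first at the double poles, then multiply by $\Delta$ and evaluate at the ten points. So $\dim R_2=15$, whereas $\dim I_2\le4\cdot5-6=14$. It remains to show that $(I^*)_2=I_2$.

In characteristic zero, $\Delta$ has log canonical threshold $3/5$. The $F$-pure thresholds of its reductions converge to this value \cite{HY,MTW}. So for large $p$ there are $q_0$ and $l\ge q_0/2$ with $\Delta^l\notin S_+^{[q_0]}$. By flatness of the Frobenius, $S_+^{[q_0q']}:\Delta^{lq'}\subseteq S_+^{[q']}$ for every power $q'$ of $p$. Hence every non-zero form $c$ satisfies $c\Delta^{(q-1)/2}\notin S_+^{[q]}$ for large $q$.

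Let $h\in(I^*)_2$. For some non-zero form $c\in R$ and large $q$ we have $ch^q=\sum r_if_i^q$ with forms $r_i\in R_{\ge q}$. Let $\Tr:S\to S$ be the $q^{-1}$-linear map which sends $(xyz)^{q-1}$ to $1$ and kills the other monomials with exponents below $q$. By the previous paragraph there is a form $w$ with $\Tr(wc\Delta^{(q-1)/2})=1$. Then
\[h=\sum_i\Tr(w\Delta^{(q-1)/2}r_i)\,f_i.\]
If $\mathfrak p$ is the ideal of one of the ten points, then $\Delta^{(q-1)/2}r_i\in\mathfrak p^{2q-1}\subseteq\mathfrak p^{[q]}$. So the coefficients of the $f_i$ are quartics through the ten points, and $h\in I$.
\end{example}

\begin{remark}[Asymptotic behavior for $a\to\infty$]
Take $n\ge n_0(d)$ forms of degree $a$, and put $\gamma=n^{1/d}/(n^{1/d}-1)$. For $t\ge a$, formula \eqref{id2} gives
\[\frac{t+d}{t-a+d}\le\Big(\frac{N_d(t)}{N_d(t-a)}\Big)^{1/d}\le\frac{t+1}{t-a+1}.\]
It follows that $\gamma a-d\le m\le\lceil\gamma a\rceil-1$. By Theorem \ref{main}, the best tight closure bound valid in all standard-graded algebras of dimension $d+1$ lies between $\gamma a-d/2$ and $\lceil\gamma a\rceil+d-1$.

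The slope $\gamma$ was obtained in \cite{BF} for $d\le2$. It was conjectured there for $d=3$ when $n$ is a cube \cite[Remark 6.6]{BF}; compare \cite{FOS} for perfect powers. We see that it is the correct slope in every dimension and for every $n\ge n_0(d)$.
\end{remark}

\begin{remark}\label{open}
The constants are large, for instance $\lambda_3=144$, and we have not optimized them. We do not prove the Fr\"oberg conjecture for constant degree and $n<n_0(d)$. For $n<2^d$ and large $a$ the Koszul relations enter, and our method does not account for them.

For admissible types and $d\ge2$, the optimal tight closure bound for standard-graded rings is in general determined only up to $\lfloor d/2\rfloor$. We also do not decide whether the inclusion in degree $m_0+d$ holds on an open set, or for the plus closure \cite[Remark 3.7]{BF}.
\end{remark}

\end{document}
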